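\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{exa}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\B}{\mathcal B}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Oc}{\mathcal O}
\newcommand{\R}{\mathcal R}
\newcommand{\M}{\mathfrak M}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\lf}{\mathfrak l}
\newcommand{\cf}{\mathfrak c}
\newcommand{\z}{\mathfrak z}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Bl}{\mathcal B^\infty_{\mathfrak l}}
\newcommand{\Hl}{H^{\mathfrak l}_\lambda}
\newcommand{\Xl}{X^{\mathfrak l}_\lambda}
\newcommand{\ant}{\mathsf s}
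\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title[Intersection cohomology as a Bethe algebra]
{Intersection cohomology of a quiver variety\\ as a Bethe algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a simple Lie algebra of type $ADE$. We identify the equivariant
intersection cohomology of affine and partially resolved quiver varieties of
$\g$ with Bethe algebras of the $\g$ Gaudin model. We prove the same for
Yangian Bethe algebras, and deduce that periodic {\sl XXX\/} chains with
minuscule sites have simple spectrum on singular weight subspaces.
\end{abstract}

\maketitle

\section{Introduction}

The Hamiltonians of the Gaudin model of a simple Lie algebra $\g$ generate a
commutative subalgebra $\B^K\subset U(\g[t])$, the Bethe algebra. It depends on
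an element $K$ of the Cartan subalgebra $\h$ and commutes with the centralizer
$\lf$ of $K$. So it acts on the $\lf$-singular vectors of a given weight in any
$\g[t]$-module. One wants to know when this action is the regular
representation of its image, and what the image means geometrically. For
$\mathfrak{gl}_N$, with $K$ zero or regular, Mukhin, Tarasov and Varchenko gave
answers in terms of Wronskians \cite{MTV1}, \cite{MTV2}. For general $\g$,
cyclicity is known on tensor products of irreducible evaluation modules at
distinct points \cite{FFRy}, \cite{R2}.

Rim\'anyi, Schechtman, Tarasov and Varchenko let a regular $K$ tend to infinity
and identified the limiting Bethe algebra with the equivariant cohomology of a
partial flag variety \cite[Theorem 3.3]{RSTV}. A Yangian version is in
\cite{GRTV}. The limiting algebra is the image of $U(\h[t])$. The extension of
their theorem to smooth quiver varieties of type $ADE$ therefore amounts to
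Kirwan surjectivity, which is now known \cite{W}, \cite{KTWWY}, \cite{MN}.
Kirwan surjectivity does not cover singular $K$, and in particular not the
periodic model $K=0$, where the higher Hamiltonians survive in the limit.

In this paper we treat all $K\in\h$, for all $\g$ of type $ADE$ and all
framings. Let $H_\la$ be the equivariant cohomology of a smooth quiver variety
and $\Hl\subset H_\la$ the subspace of $\lf$-singular vectors. We show that
$\Hl$ is the regular representation of the image of $\B^K$, and of its limit
along the ray through $K$. The generator is the unit class. By a theorem of
Nakajima, $\Hl$ is the equivariant intersection cohomology $IH^*_G(\Xl)$ of the
quiver variety whose stability parameter has centralizer $\lf$. Thus
$IH^*_G(\Xl)$ is a Bethe algebra. The theorem of \cite{RSTV} is the case
$\g=\mathfrak{sl}_N$, $\lf=\h$, with framing $n\omega_1$. To our knowledge the
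result is new in types $D$ and $E$ for singular $K$.

The main step concerns the affine Lie algebra $\gh$. We show that a singular
weight subspace of a graded $\gh$-module of positive level is free over the
algebra of functions on monodromy-free opers, acting through $\B^0$. For
irreducible integrable modules of level one the rank is one. The proof combines
a theorem of Frenkel and Gaitsgory \cite{FG} with the exactness of a functor of
coinvariants.

In particular, the intersection cohomology of these quiver varieties is a
commutative ring. Such a structure was predicted by Proudfoot, see \cite{BP},
and by McBreen and Proudfoot \cite{MP}. These papers construct it for
hypertoric varieties. For Schubert varieties and slices in affine Grassmannians,
rings of this kind arise from shift of argument algebras, see \cite{H},
\cite{IKR}.

Section \ref{sec:rep} introduces the modules and the Bethe algebras. Section
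\ref{sec:quiver} contains the main result, Theorem \ref{main}. Section
\ref{sec:opers} proves the statement on $\gh$-modules. Section \ref{sec:yang}
treats Yangians and spin chains. The Appendix computes the leading terms of
$\B^K$.

\section{Representations of current algebra $\g[t]$}
\label{sec:rep}

\subsection{Lie algebra $\g$}
Let $\g$ be a complex simple Lie algebra of type $ADE$ and rank $r$. Identify
$\g$ with $\g^*$ by the invariant form for which $(\alpha,\alpha)=2$ for all
roots. Let $\{x_a\}$, $\{x^a\}$ be dual bases of $\g$. We write $P$, $Q$ for the
weight and root lattices, $W$ for the Weyl group, $\rho$ for the half-sum of
positive roots, $h^\vee$ for the dual Coxeter number, and $V_\la$ for the
irreducible module of dominant highest weight $\la$.

The letter $\lf$ denotes a reductive subalgebra of $\g$ containing $\h$. Write
\[
\lf=\cf\oplus\lf_1\oplus\dots\oplus\lf_m,
\]
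where $\cf$ is the center and the $\lf_j$ are simple. They are again of type
$ADE$. For a $\g$-module $M$, let $M^\lf_\la$ be the space of vectors of weight
$\la$ killed by the positive root vectors of $\lf$. For $\lf=\g$ we write
$M^{sing}_\la$.

\subsection{Current algebra and affine Lie algebra}
Put $x[n]=x\otimes t^n$ and $\deg x[n]=n$. We write the relations of
$\gh=\g[t,t^{-1}]\oplus\C c$ as
\[
[x[m],y[n]]=[x,y][m+n]+n\,\delta_{m+n,0}\,(x,y)\,c .
\]
Thus the usual loop variable is $t^{-1}$, and $t\g[t]$ consists of creation
operators. Let $\Oc_k$ be the category of $\Z_{\ge0}$-graded $\gh$-modules with
finite-dimensional components on which $c=k$. For a graded space $M$, let
$\ch M$ be its Hilbert series in $q$.

We use the following form of the Frenkel--Kac theorem \cite{FK}. For every class
in $P/Q$ there is, up to a shift of grading, a unique irreducible integrable
module $L\in\Oc_1$ with weights in that class. For every $\mu$ in the class, the
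weight subspace $L_\mu$ is freely generated over $U(t\h[t])$ by one vector
$v_\mu$, and
\begin{equation}
\label{FK}
\deg v_\mu=\tfrac12(\mu,\mu)+\mathrm{const}.
\end{equation}

\subsection{Weyl modules}
Let $\La=\sum_i w_i\omega_i$ be a dominant weight. The Weyl module $W_\La$ is the
largest finite-dimensional $\g[t]$-module generated by a vector of weight $\La$
killed by $t\h[t]$ and by all $e_\alpha[n]$ with $\alpha>0$, $n\ge0$. It is
graded. Let $\varpi$ be the anti-involution of $U(\g[t])$ that fixes $\h[t]$ and
interchanges the Chevalley generators $e_i[n]$ and $f_i[n]$. Let $W_\La^\vee$ be
the dual space of $W_\La$, made into a module by $\varpi$.

\begin{lem}
\label{quot}
Let $L$ be the level one module with weights in $\La+Q$. There is a homogeneous
surjection of $\g[t]$-modules $L\to W_\La^\vee$.
\end{lem}

\begin{proof}
By \cite[Theorem 7]{FL}, $W_\La$ is a Demazure module in $L$. In our convention
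this is a grading reversing embedding $W_\La\subset L$ under which $x[n]$ acts
as $x[-n]$. The contravariant form of $L$ is nondegenerate, and the adjoint of
$x[n]$ is $\varpi(x)[-n]$. Pairing with $W_\La$ gives the required map.
\end{proof}

\subsection{Bethe algebra}
Let $\VV_0\in\Oc_{-h^\vee}$ be the vacuum module, induced from the trivial
$\g[t^{-1}]$-module. Identify it with $U=U(t\g[t])$. Its $\g[t^{-1}]$-invariants
form a graded commutative subalgebra $\z\subset U$, the Feigin--Frenkel center.
Define a derivation $T$ of $U$, a homomorphism $p:U\to\C[\g]$, and an element
$S_\g\in\z$ by
\[
T\,x[n]=n\,x[n+1],\qquad p(x[n])=\delta_{n1}\,x,\qquad
S_\g=\sum_a x_a[1]\,x^a[1].
\]

\begin{thm}[\cite{FF}, \cite{F}, \cite{R1}]
\label{FF}
\strut
\begin{enumerate}
\item[(i)] The algebra $\z$ is freely generated by elements $T^kS_i$, $k\ge0$,
$i=1,\dots,r$, where the $S_i$ are homogeneous and the $p(S_i)$ freely generate
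the algebra of invariant polynomials on $\g$.
\item[(ii)] The algebra $\z$ is the centralizer of $S_\g$ in $U$.
\qed
\end{enumerate}
\end{thm}

For $K\in\h$ consider the algebra homomorphism
\[
\Phi^K:U\to U(\g[t])[[u^{-1}]],\qquad
x[n]\mapsto x\otimes(u-t)^{-n}+\delta_{n1}(K,x).
\]
The Bethe algebra $\B^K$ is generated by the coefficients of the series
$\Phi^K(a)$, $a\in\z$. It is commutative and commutes with the centralizer of $K$
in $\g$, see \cite{FFRe}, \cite{FFT}, \cite{KMR}. For $\mathfrak{gl}_N$ this
construction gives the row determinant used in \cite{RSTV}, see \cite{CM}.

The algebra $\B^0=\B^0_\g$ is graded. For $\lf$ as above, define the graded
commutative algebra
\[
\Bl=U(\cf[t])\otimes\B^0_{\lf_1}\otimes\dots\otimes\B^0_{\lf_m}
\subset U(\lf[t]).
\]
It commutes with $\lf$. The extreme cases are $\B^\infty_\h=U(\h[t])$ and
$\B^\infty_\g=\B^0$.

\begin{lem}
\label{anti}
The antipode $\ant$ of $U(\g[t])$ preserves $\B^0$. The map $\varpi$ preserves
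$\B^K$ and $\Bl$.
\end{lem}

\begin{proof}
Both maps restrict to anti-automorphisms of $U$ fixing $S_\g$, so they preserve
$\z$ by Theorem \ref{FF}(ii). Further, $\ant$ commutes with $\Phi^0$, and
$\varpi$ commutes with $\Phi^K$. The same argument applies to each $\lf_j$.
\end{proof}

The dilation $t\mapsto st$ takes $\B^K$ to $\B^{sK}$. Hence the limit of
$\B^{sK}$ as $s\to\infty$ is spanned by the top degree components of the
elements of $\B^K$.

\begin{lem}
\label{limit}
Let $\lf$ be the centralizer of $K$. For every $b\in\Bl$ homogeneous of degree
$n$, the algebra $\B^K$ contains an element equal to $b$ plus terms of degree
less than $n$.
\end{lem}

The proof is given in the Appendix. The lemma extends \cite[Lemma 2.2]{RSTV} and
is a Gaudin counterpart of \cite[Theorem A]{IR}; see also \cite{KMR}.

\begin{thm}
\label{levelone}
Let $L\in\Oc_1$ be irreducible and integrable, and let $\la$ be an
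$\lf$-dominant weight of $L$. Then $L^\lf_\la=\Bl\,v_\la$.
\end{thm}

We prove this theorem in Section \ref{sec:opers}.

\section{Equivariant cohomology of quiver varieties}
\label{sec:quiver}

\subsection{Quiver varieties}
Fix $\La=\sum_i w_i\omega_i$. For $\la=\La-\sum_i n_i\alpha_i$, let $\M_\la$ be the
smooth quiver variety with dimension vector $(n_i)$, framing $(w_i)$ and positive
stability parameter \cite{N1}. It is nonempty exactly when $\la$ is a weight of
$V_\La$. The group $G=\prod_i GL_{w_i}$ acts on it. Put
\[
A=H^*_G(pt,\C),\qquad H_\la=H^*_G(\M_\la,\C),\qquad H=\bigoplus_\la H_\la .
\]
Let $A_+\subset A$ be the augmentation ideal and $1_\la\in H_\la$ the unit class.
Give $H^{2j}_G(\M_\la,\C)$ the degree $j+\frac12(\la,\la)$.

Call $\lf$ standard if its roots are generated by a subset of the simple roots.
Every $K\in\h$ is $W$-conjugate to an element with standard centralizer. For
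standard $\lf$, take a stability parameter that is zero at the simple roots of
$\lf$ and positive at the other simple roots. Let $\Xl$ be the image of $\M_\la$
in the corresponding quiver variety. Then $X^\h_\la=\M_\la$, while $X^\g_\la$ is
an affine cone.

We need the following known facts.

\begin{thm}
\label{known}
\strut
\begin{enumerate}
\item[(i)] The $A$-module $H_\la$ is free of finite rank and has no odd part.
Moreover, $H_\la/A_+H_\la=H^*(\M_\la,\C)$.
\item[(ii)] The space $H$ is a graded $\g[t]$-module with weight subspaces
$H_\la$. The action is $A$-linear, and $\h[t]$ acts by multiplication by
characteristic classes.
\item[(iii)] Up to a shift of grading, $H/A_+H\cong W_\La^\vee$.
\item[(iv)] Let $\lf$ be standard and let $\la$ be an $\lf$-dominant weight of
$V_\La$. Then $\Hl$ is the summand $IH^*_G(\Xl,\C)$ of $H_\la$ given by the
decomposition theorem for the semismall resolution $\M_\la\to\Xl$. The elements
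of $U(\lf[t])$ of weight zero act on $H_\la$ by correspondences over $\Xl$.
\qed
\end{enumerate}
\end{thm}

Part (i) is in \cite[Section 7]{N2}, and part (ii) is in \cite{V}. Part (iii) is
the dual form of \cite[Proposition 4.4, Theorem 1.2]{KN}; see also
\cite[Section 8]{KTWWY}. For part (iv) see \cite{N3}, and \cite[Section 15]{N2}
if $\lf=\g$. There the direct image of the constant sheaf is decomposed into
intersection complexes of the stable loci, and the multiplicity spaces are the
irreducible $\lf$-modules.

\subsection{$\Hl$ as a regular representation}
Let $M$ be an $A$-module with an $A$-linear action of a commutative algebra $\B$.
Denote by $\B(M)$ the image of $A\otimes\B$ in $\End_A(M)$. We call $M$ regular if
$M\cong\B(M)$, and coregular if $M\cong\Hom_A(\B(M),A)$, as $\B(M)$-modules. Let
$H^\vee=\Hom_A(H,A)$, with the action of $\g[t]$ defined by $\varpi$.

If $\la$ is $\lf$-dominant, then $1_\la\in\Hl$. Indeed, for a positive root
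$\alpha$ of $\lf$, the class $e_\alpha1_\la$ has cohomological degree
$-2(\la,\alpha)-2<0$.

\begin{thm}
\label{main}
Let $K$ be any element of $\h$, let $\lf$ be its centralizer, and let $\la$ be an
$\lf$-dominant weight of $V_\La$.
\begin{enumerate}
\item[(i)] The maps
\[
\Bl(\Hl)\to\Hl,\qquad \B^K(\Hl)\to\Hl,\qquad b\mapsto b\,1_\la,
\]
are bijective. Thus $\Hl$ is the regular representation of both algebras.
\item[(ii)] The algebra $\Bl(\Hl)$ is the associated graded algebra of
$\B^K(\Hl)$ for the filtration by the degree of operators.
\item[(iii)] The module $(H^\vee)^\lf_\la$ is coregular for both $\Bl$ and $\B^K$.
\item[(iv)] If $\lf$ is standard, the first map in {\rm(i)} is a degree doubling
isomorphism
\[
\Bl(\Hl)\cong IH^*_G(\Xl,\C).
\]
It makes $IH^*_G(\Xl,\C)$ a commutative graded algebra over $H^*_G(\Xl,\C)$ with
unit $1_\la$. For $\lf=\h$ the product is the cup product.
\end{enumerate}
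\end{thm}

\begin{proof}
Put $M=\Hl$ and $\bar H=H/A_+H$. Lemma \ref{quot} and Theorem \ref{known}(iii)
give a homogeneous surjection $L\to\bar H$. Since $L_\la=U(t\h[t])v_\la$, the
image of $v_\la$ spans the lowest nonzero component of $\bar H_\la$. So it is a
nonzero multiple of the unit class.

All these modules are sums of finite-dimensional $\g$-modules. Hence
$L^\lf_\la\to\bar H^\lf_\la$ is surjective and $\bar H^\lf_\la=M/A_+M$. Theorem
\ref{levelone} now gives
\begin{equation}
\label{cyc}
\bar H^\lf_\la=\Bl\,1_\la .
\end{equation}
This argument works for any reductive $\lf\supset\h$. By the graded Nakayama
lemma, $M=\Bl(M)1_\la$. By Lemma \ref{limit}, every homogeneous vector of $M$ then
lies in $\B^K(M)1_\la$ modulo vectors of $M$ of smaller degree. Induction on the
degree gives $M=\B^K(M)1_\la$. In a commutative algebra of operators with a
cyclic vector, an operator killing that vector is zero. This proves (i).

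The top components of the elements of $\B^K(M)$ span a commutative subalgebra of
$\End_A(M)$. It contains $\Bl(M)$ by Lemma \ref{limit}. By (i), $\Bl(M)$ is a
maximal commutative subalgebra. This proves (ii).

The space $H_\la$ is the direct sum of $M$ and the sum of the images in $H_\la$ of
the negative root vectors of $\lf$. Therefore $(H^\vee)^\lf_\la=\Hom_A(M,A)$, and
$b$ acts there as the transpose of $\varpi(b)$. So (iii) follows from (i) and
Lemma \ref{anti}.

The isomorphism in (iv) follows from (i) and Theorem \ref{known}(iv). The product
is $(b1_\la)\cdot y=by$. It is $H^*_G(\Xl,\C)$-linear in $y$, because $b$ acts by a
correspondence over $\Xl$. Being commutative, it is bilinear. For $\lf=\h$, a
bilinear product with unit $1_\la$ is the cup product.
\end{proof}

Specializing part (iii) at a point of $\operatorname{Spec}A$, we obtain the
following statement. No genericity of the equivariant parameters is required.

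\begin{cor}
For every maximal ideal $\mathfrak m\subset A$, each common eigenspace of $\B^K$
in $(H^\vee/\mathfrak mH^\vee)^\lf_\la$ is one-dimensional.
\qed
\end{cor}

\begin{exa}
Let $\g=\mathfrak{sl}_N$ and $\La=n\omega_1$. Then $\M_\la$ is the cotangent bundle
of a partial flag variety $\mathcal F_\la$. Up to signs, $H$ and $H^\vee$ are the
modules $\frac1D\mathcal V^-$ and $\mathcal V^+$ of \cite{RSTV}, where the center of
$\mathfrak{gl}_N[t]$ supplies the algebra $A$. For $\lf=\h$, the regular and
coregular modules are isomorphic by Poincar\'e duality on $\mathcal F_\la$. We
recover \cite[Theorem 3.3]{RSTV}.
\end{exa}

\begin{rem}
The cyclicity of $(W_\La^\vee)^\lf_\la$ over $\Bl$ can fail if $\g$ is not simply
laced. In type $C_3$ one has $W_{\omega_2}=V_{\omega_2}$, and $\h[t]$ acts by zero on
its two-dimensional zero weight subspace.
\end{rem}

\section{Level one modules and the geometric Langlands correspondence}
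\label{sec:opers}

We describe the action of $\B^0$ on $L^{sing}_\la$ in terms of opers. The use of
coinvariants with modules of critical level goes back to \cite{FFRe}. Proving
regularity by comparing graded characters is the method of \cite{MTV1}. Tensoring
with a level one module is familiar from the coset construction, see \cite{ACL}.

\subsection{Modules of critical level}
The module $\VV_0$ is a vertex algebra with
$Y(x[1],z)=\sum_{n\in\Z}x[n]z^{n-1}$. For $a\in\z$, the coefficients of $Y(a,z)$
act on smooth $\gh$-modules of level $-h^\vee$ by endomorphisms. They
topologically generate the center of the completed enveloping algebra
\cite[Section 4.3]{F}.

Fix a dominant weight $\la$. Let $\VV\in\Oc_{-h^\vee}$ be induced from the
$\g[t^{-1}]$-module $V_\la^*$, placed in degree zero and killed by
$t^{-1}\g[t^{-1}]$. Put $E=\End_{\gh}(\VV)$, allowing endomorphisms of all degrees.

\begin{thm}[\cite{FG}]
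\label{FG}
The algebra $E$ is generated by the coefficients of $Y(a,z)$, $a\in\z$. It is the
algebra of functions on the scheme of monodromy-free opers on the disc with
regular singularity of the type prescribed by $V_\la^*$. The module $\VV$ is free
over $E$, and
\begin{equation}
\label{chE}
\ch E=\frac{\prod_{\alpha>0}\bigl(1-q^{(\la+\rho,\alpha)}\bigr)}
{\prod_{n\ge1}(1-q^n)^r}\,.
\end{equation}
\end{thm}

The derivation $\partial=d/dt$ of $\gh$ preserves $\g[t^{-1}]$. Hence it acts on
$\VV_0$ and preserves $\z$. It lowers the degree by one.

\begin{lem}
\label{coord}
Let $v$ be a vector of a smooth module of level $-h^\vee$, killed by
$t^{-1}\g[t^{-1}]$. For $a\in\VV_0=U$ homogeneous of degree $d$,
\begin{equation}
\label{YPhi}
Y(e^{u\partial}a,u^{-1})\,v=u^{2d}\,\Phi^0(a)\,v .
\end{equation}
\end{lem}

\begin{proof}
Put $\theta=ut/(u-t)$, expanded in powers of $u^{-1}$. For a polynomial $f(t)$ and
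$a'\in\VV_0$ we have
\[
Y\bigl((x\otimes f)a',u^{-1}\bigr)v=
\bigl(x\otimes f(\theta)\bigr)Y(a',u^{-1})v-f(-u)\,Y(a',u^{-1})\,xv .
\]
For $f=1$ this is the $\g$-equivariance of $Y$. For $f=t^n$, $n\ge1$, it is the
formula for $Y(x[n]a',z)$ as a normally ordered product. Indeed, the regular part
of $Y(x[n],z)$ is $x\otimes(t/(1-zt))^n$, and the singular part takes $v$ to
$-(-z)^{-n}xv$.

By linearity, $f$ and $a'$ may depend polynomially on $u$. Take $f=(t+u)^n$ with
$n\ge1$. Then $f(-u)=0$ and $f(\theta)=u^{2n}(u-t)^{-n}$. Since
$e^{u\partial}(x[n]a')=(x\otimes(t+u)^n)\,e^{u\partial}a'$, formula \eqref{YPhi}
follows by induction on the length of a monomial $a$.
\end{proof}

\begin{cor}
\label{psi}
There is a surjective homomorphism of graded algebras $\psi:\B^0\to E$ such that
$\psi(b)v=\ant(b)v$ for all $v\in V_\la^*$.
\end{cor}

\begin{proof}
By \eqref{YPhi}, every generator of $\B^0$ agrees on $V_\la^*$ with an element of
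$E$. This element is unique, since $V_\la^*$ generates $\VV$. If $b,b'$ agree with
$\phi,\phi'$, then $bb'v=b\phi'v=\phi'\phi v$. We obtain a homomorphism $\B^0\to E$.
By \eqref{YPhi} and induction on $\deg a$, its image contains all coefficients of
$Y(a,z)$, $a\in\z$. So it is surjective. Compose it with $\ant$, using Lemma
\ref{anti}.
\end{proof}

\subsection{Coinvariants}

\begin{lem}
\label{exact}
If $\kappa>0$, the functor $N\mapsto N/\g[t]N$ is exact on $\Oc_{\kappa-h^\vee}$.
\end{lem}

\begin{proof}
The Sugawara operator
\[
\Omega=\sum_a x_ax^a+2\sum_{n>0}\sum_a x_a[n]\,x^a[-n]
\]
preserves the graded components of $N$ and satisfies
$[\Omega,x[n]]=2\kappa n\,x[n]$. Let $N^{(s)}$ be its generalized eigenspace with
eigenvalue $s$. Then $x[n]N^{(s)}\subset N^{(s+2\kappa n)}$.

Let $N'$ be the subspace killed by $t^{-1}\g[t^{-1}]$. On $N'$ the operator
$\Omega$ is the Casimir operator of $\g$. So it is diagonalizable there, its
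eigenvalues are nonnegative, and its kernel consists of $\g$-invariants. Every
nonzero vector of $N$ is taken to a nonzero vector of $N'$ by a product of
operators $x[-n]$, $n>0$. Hence all eigenvalues of $\Omega$ on $N$ are nonnegative.
It follows that $N^{(0)}\subset N'$, and so $\g N^{(0)}=0$. Therefore
\[
\g[t]N\subset\bigoplus_{s>0}N^{(s)}\subset\Omega N\subset\g[t]N .
\]
Thus $N/\g[t]N$ is naturally isomorphic to $N^{(0)}$, which is exact in $N$.
\end{proof}

\begin{thm}
\label{free}
Let $k>0$ and let $L$ be any module in $\Oc_k$. The action of $\B^0$ on
$L^{sing}_\la$ factors through $\psi$, and $L^{sing}_\la$ is a free graded
$E$-module.
\end{thm}

\begin{proof}
For $N\in\Oc_{-h^\vee}$ put $F(N)=(N\otimes L)/\g[t](N\otimes L)$. By Lemma
\ref{exact} with $\kappa=k$, the functor $F$ is exact.

As a $\g[t]$-module, $\VV=U(\g[t])\otimes_{U(\g)}V_\la^*$. So $F(\VV)$ is the space
of $\g$-coinvariants of $V_\la^*\otimes L$. If $v^*$ is a lowest weight vector of
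$V_\la^*$, the map $y\mapsto[v^*\otimes y]$ is a graded isomorphism
$L^{sing}_\la\to F(\VV)$. The algebra $E$ acts on $F(\VV)$ through the first
factor. For $b\in\B^0$ we have
\[
[v^*\otimes by]=[\ant(b)v^*\otimes y]=[\psi(b)v^*\otimes y].
\]
This proves the first statement.

Put $\bar\VV=\VV/E_{>0}\VV$, so that $F(\bar\VV)=F(\VV)/E_{>0}F(\VV)$. Since $\VV$
is free over $E$, the filtration of $\VV$ by the $\gh$-submodules $E_{\ge d}\VV$
has successive quotients $E_d\otimes\bar\VV$. This filtration is finite in each
degree. Exactness of $F$ gives
\[
\ch F(\VV)=\ch E\cdot\ch F(\bar\VV).
\]
By the graded Nakayama lemma, a homogeneous lift of $F(\bar\VV)$ defines a
surjection $E\otimes F(\bar\VV)\to F(\VV)$. The characters agree, so it is an
isomorphism.
\end{proof}

\subsection{The level one case}

\begin{thm}
\label{rankone}
Let $L\in\Oc_1$ be irreducible and integrable, and let $\la$ be a dominant weight
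of $L$. Then $L^{sing}_\la$ is a free $E$-module of rank one, generated by $v_\la$.
In particular, $L^{sing}_\la=\B^0v_\la$.
\end{thm}

\begin{proof}
The Weyl character formula gives
$\ch L^{sing}_\la=\sum_{w\in W}(-1)^w\ch L_{\la+\rho-w\rho}$. By \eqref{FK},
\[
\deg v_{\la+\rho-w\rho}=\deg v_\la+(\la+\rho,\rho-w\rho).
\]
The Weyl denominator formula and \eqref{chE} now give
\[
\ch L^{sing}_\la=q^{\deg v_\la}\,
\frac{\sum_{w}(-1)^wq^{(\la+\rho,\rho-w\rho)}}{\prod_{n\ge1}(1-q^n)^r}
=q^{\deg v_\la}\ch E .
\]
By Theorem \ref{free}, the module $L^{sing}_\la$ has one free generator, of degree
$\deg v_\la$. This component of $L_\la$ is spanned by $v_\la$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{levelone}]
Let $Q_\lf$ be the root lattice of $\lf$. The space
$N=\bigoplus_{\mu\in\la+Q_\lf}L_\mu$ is stable under $\lf[t,t^{-1}]$. It is
integrable of level one for each $\widehat\lf_j$, since all roots have the same
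length.

Choose an $\lf$-dominant $\nu\in\la+Q_\lf$ of minimal length. By \eqref{FK}, the
vector $v_\nu$ is killed by $t^{-1}\lf[t^{-1}]$ and by the positive root vectors of
$\lf$. Integrable highest weight modules and Fock modules are irreducible. So
$v_\nu$ generates a submodule
\[
N'\cong U(t\cf[t])\otimes L^{(1)}\otimes\dots\otimes L^{(m)},
\]
where $L^{(j)}$ is an irreducible integrable $\widehat\lf_j$-module of level one.

Let $\mu\in\la+Q_\lf$, and let $\mu_j$ be its restriction to $\h\cap\lf_j$. By
\eqref{FK} for the algebras $\lf_j$, the vector
$1\otimes v_{\mu_1}\otimes\dots\otimes v_{\mu_m}$ has weight $\mu$ and degree
$\deg v_\nu+\frac12(\mu,\mu)-\frac12(\nu,\nu)=\deg v_\mu$. Hence it is proportional
to $v_\mu$. It follows that $N'=N$ and
\[
L^\lf_\la=U(t\cf[t])\otimes(L^{(1)})^{sing}_{\la_1}\otimes\dots\otimes
(L^{(m)})^{sing}_{\la_m}.
\]
It remains to apply Theorem \ref{rankone} to each $\lf_j$.
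\end{proof}

This completes the proof of Theorem \ref{main}, given Lemma \ref{limit}. The
surjection $L^{sing}_\la\to\bar H^{sing}_\la$ also yields the following statement.

\begin{cor}
For a dominant weight $\la$ of $V_\La$, the ring $IH^*(X^\g_\la,\C)$ is a graded
quotient of the algebra $E$ of functions on monodromy-free opers.
\qed
\end{cor}

\section{Relations with Yangians and quantum cohomology}
\label{sec:yang}

\subsection{Yangian Bethe algebra}
Let $\Y$ be the Yangian of $\g$, filtered so that $\gr\Y=U(\g[t])$. Let $\R(u)$ be
its universal $R$-matrix. Let $C$ be an element of the maximal torus of the simply
connected group of $\g$, and let $\lf\subset\g$ be its centralizer. The Bethe
algebra $B(C)\subset\Y$ is generated by the coefficients of the transfer matrices
\[
\mathsf t_V(u)=(\tr_V\otimes1)\bigl((C\otimes1)\R(u)\bigr),
\]
where $V$ runs over the fundamental $\Y$-modules. It is commutative and commutes
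with $\lf$. By \cite[Theorem A]{IR},
\begin{equation}
\label{grB}
\gr B(C)=\Bl .
\end{equation}
In \cite{IR} the right hand side is the universal Gaudin subalgebra of
$U(\lf[t])$, the image of the center at the critical level. It coincides with
$\Bl$ by Lemma \ref{coord}, applied for each $\lf_j$ to the generator of the module
induced from the trivial $t^{-1}\lf_j[t^{-1}]$-module.

The Rees algebra $\Y_\hbar$ of $\Y$ acts on the graded free $A[\hbar]$-module
$\tilde H=\bigoplus_\la H^*_{G\times\C^*}(\M_\la,\C)$, and
$\tilde H/\hbar\tilde H=H$, see \cite{V}. Let $B_\hbar(C)\subset\Y_\hbar$ be the
Rees algebra of $B(C)$.

\begin{thm}
\label{yang}
For every $C$ and every $\lf$-dominant weight $\la$ of $V_\La$, the space
$\tilde H^\lf_\la$ is the regular representation of the image of
$A\otimes B_\hbar(C)$, with generator $1_\la$. For standard $\lf$, this identifies
the image with $IH^*_{G\times\C^*}(\Xl,\C)$.
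\end{thm}

\begin{proof}
The quotient of $\tilde H^\lf_\la$ by $A_+$ and $\hbar$ is $\bar H^\lf_\la$. By
\eqref{grB} and \eqref{cyc}, it is generated by $1_\la$ over $B_\hbar(C)$. The graded
Nakayama lemma gives the first statement. The second one holds because the
decomposition in Theorem \ref{known}(iv) is $G\times\C^*$-equivariant.
\end{proof}

\begin{rem}
For cotangent bundles of flag varieties, $C$ is the parameter of quantum
multiplication \cite{GRTV}. McBreen and Proudfoot conjecture that the intersection
cohomology of a symplectic cone is a specific quotient of the quantum cohomology of
its resolution at a singular value of this parameter \cite{MP}. Theorem \ref{yang}
with $C=1$ is the corresponding statement for Bethe algebras. We do not prove that
our ring coincides with their quotient.
\end{rem}

\subsection{Spin chains}

\begin{thm}
\label{chain}
Let $M$ be a tensor product of fundamental $\Y$-modules. Assume that $M$ is
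generated by the product $v$ of their highest weight vectors, as is the case when
$M$ is irreducible. Then for all $C$ and $\la$, the dual space of $M^\lf_\la$ is a
cyclic $B(C)$-module. Hence the image of $B(C)$ in $\End(M^\lf_\la)$ is maximal
commutative, it has dimension $\dim M^\lf_\la$, and its common eigenspaces are
one-dimensional.
\end{thm}

\begin{proof}
Let $\La$ be the weight of $v$. Filter $M=\Y v$ by the filtration of $\Y$. The weight
$\La$ is the highest weight of $M$ and has multiplicity one. So $\gr M$ is a quotient
of $W_\La$. The dimension of $W_\La$ is the product of the dimensions of the
fundamental factors, see \cite{FL}, \cite{TG}. Hence $\gr M=W_\La$.

The filtration is $\g$-stable. So the dual space of $M^\lf_\la$ has associated graded
space $(W_\La^\vee)^\lf_\la$, on which $\gr B(C)=\Bl$ acts through $\varpi$. This module
is cyclic by Lemmas \ref{quot}, \ref{anti} and Theorem \ref{levelone}. A lift of its
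homogeneous generator generates the dual space of $M^\lf_\la$.
\end{proof}

For $\mathfrak{gl}_N$, results of this kind are in \cite{MTV3}, \cite{MTV4}. For
$\mathfrak{so}_{2r}$, a description of the Bethe algebra by Wronskian equations is
conjectured in \cite{EV}. We do not address those equations.

Let $x$, $J(x)$, $x\in\g$, be Drinfeld's generators of $\Y$ \cite{D}. For minuscule
$\omega_i$, the fundamental module $V_{\omega_i}(z)$ is the space $V_{\omega_i}$ with
$J(x)$ acting as $zx$.

\begin{cor}
Let $M=V_{\omega_{i_1}}(z_1)\otimes\dots\otimes V_{\omega_{i_n}}(z_n)$, where the
weights are minuscule and $\operatorname{Re}z_s=0$ for all $s$. Let $C$ lie in the
compact torus. Then $B(C)$ is diagonalizable with simple spectrum on every
$M^\lf_\la$.
\end{cor}

\begin{proof}
We use a Hermitian form, as in the type $A$ arguments of \cite{MTV3}, \cite{IMR}. Let
$*$ be the antilinear anti-involution of $\g$ equal to $-1$ on the compact form.
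Drinfeld's relations are preserved if we put $J(x)^*=-J(x^*)$. The resulting map
commutes with the coproduct
\[
\Delta J(x)=J(x)\otimes1+1\otimes J(x)+
\tfrac12\Bigl[x\otimes1,\sum_a x_a\otimes x^a\Bigr].
\]
Hence $M$ has a positive definite Hermitian form for which $a^*$ is adjoint to $a$,
for all $a\in\Y$. In particular, $M$ is semisimple, whatever the order of the
factors. For some order the product is generated by its highest weight vector
\cite{TG}, and then it is irreducible. The highest weight vector of $M$ has the same
Drinfeld polynomials, so this irreducible module is a subquotient of $M$. Comparing
dimensions, we see that $M$ is irreducible.

It remains to show that $B(C)^*=B(C)$. Then $B(C)$ acts by commuting normal
operators, and Theorem \ref{chain} finishes the proof.

Put $u^*=-u$. Then $*$ commutes with the shift $\tau_u:J(x)\mapsto J(x)+ux$. By
\cite{D}, \cite{GTW}, $\R$ is the unique series $1+O(u^{-1})$ satisfying
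\[
(\Delta\otimes1)\R=\R_{13}\R_{23},\quad(1\otimes\Delta)\R=\R_{13}\R_{12},\quad
(\tau_u\otimes1)\Delta^{op}(a)\cdot\R=\R\cdot(\tau_u\otimes1)\Delta(a).
\]
The series $(\R^{*\otimes*})^{-1}$ satisfies the same conditions. So
$\R^{*\otimes*}=\R^{-1}=(\ant\otimes1)\R$, where $\ant$ is now the antipode of $\Y$.

Apply the linear functional $a\mapsto\overline{\tr_V(Ca^*)}$ to the first factor. We
get $\mathsf t_V(u)^*=\mathsf t_{V'}(u)$, where $a$ acts on $V'$ by the complex
conjugate of the matrix of $\ant(a)^*$ in $V$. Here we used that
$x\mapsto\ant(x)^*$ fixes the compact form, and hence $C$. The module $V'$ is
irreducible and is dual to $V$ as a $\g$-module. So it is fundamental.
\end{proof}

The case $C=1$, $z_1=\dots=z_n=0$ is the homogeneous periodic chain. It includes the
vector and spinor chains of $\mathfrak{so}_{2r}$, and the chains of $E_6$ and $E_7$
with sites of dimension $27$ and $56$.

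\appendix
\section*{Appendix. Leading terms of the Bethe algebra}
\refstepcounter{section}

We prove Lemma \ref{limit}. Let $\lf$ be the centralizer of $K$, and put
\[
\z_\lf=U(t\cf[t])\otimes\z_{\lf_1}\otimes\dots\otimes\z_{\lf_m}\subset U .
\]
The algebra $\Bl$ is generated by the coefficients of $\Phi^0(a)$, $a\in\z_\lf$.

Let $\sigma$ be the automorphism $x[n]\mapsto x[n]+\delta_{n1}(K,x)$ of $U$. It
commutes with $T$ and $\ad\lf$, and $\Phi^K=\Phi^0\circ\sigma$. Put $Z=\sigma(\z)$.
Call $\tilde y\in Z$ a lift of $y\in U_d$ if $\tilde y-y\in U_{>d}$. The homogeneous
elements that have lifts span a graded commutative subalgebra $Z'\subset U$. It is
$T$-stable, and its elements are $\lf$-invariant.

We regard polynomials on $\lf$ as polynomials on $\g$ by means of the orthogonal
projection $x\mapsto x_\lf$.

\begin{lem}
\label{slice}
For every homogeneous $\lf$-invariant polynomial $f$ on $\lf$ of degree $d$, there
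is $a\in Z$ such that $p(a)$ equals $f$ plus terms of degree greater than $d$.
\end{lem}

\begin{proof}
By Theorem \ref{FF}(i), $p(Z)$ consists of the polynomials $\phi(K+x)$ with $\phi$
invariant on $\g$. The stabilizer of $K$ in $W$ is the Weyl group $W_\lf$ of $\lf$.
Choose a polynomial on $\h$ whose $d$-jet at $K$ is that of $f(h-K)$ and whose
$d$-jets at the other points of $WK$ vanish. Sum its $W$-translates, divide by
$|W_\lf|$, and extend the result to an invariant polynomial $\phi$ on $\g$. Then
\[
\phi(K+y)=f(y)+O(|y|^{d+1})
\]
for $y\in\h$. By $\lf$-invariance, this holds for $y\in\lf$.

Apply the inverse function theorem to the map $(\xi,y)\mapsto e^{\ad\xi}(K+y)$ on
$\lf^\perp\times\lf$. It shows that, for small $x\in\g$, the element $K+x$ is conjugate
to $K+y$ with $y\in\lf$ and $y=x_\lf+O(|x|^2)$. Hence
$\phi(K+x)=f(x_\lf)+O(|x|^{d+1})$.
\end{proof}

\begin{lem}
\label{low}
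We have $Z'=\z_\lf$.
\end{lem}

\begin{proof}
The map $p$ is injective in degrees $0$ and $1$. Its kernel in degree $2$ is
$\g\otimes t^2$. Lemma \ref{slice} with $d=1$ gives $\cf\otimes t\subset Z'$, and so
$t\cf[t]\subset Z'$ by $T$-stability. With $d=2$ it gives $S_{\lf_j}+y_j[2]\in Z'$ for
some $y_j\in\g$. By $\lf$-invariance, $y_j\in\cf$. Hence $S_{\lf_j}\in Z'$.

Let $y\in Z'$. It commutes with all $K[n]$, $n\ge1$. Write $y$ as the symmetrization of
a polynomial $\eta$ in the root vectors $e_\alpha[k]$ and the elements of $t\h[t]$.
Symmetrization commutes with the adjoint action, so
\[
\sum_{\alpha,k}\alpha(K)\,e_\alpha[k+n]\,\frac{\partial\eta}{\partial e_\alpha[k]}=0 .
\]
For large $n$, the variables $e_\alpha[k+n]$ do not occur in $\eta$. So $\eta$ does not
depend on $e_\alpha[k]$ if $\alpha(K)\ne0$. Thus $y\in U(t\lf[t])$. Since $y$ commutes
with all $S_{\lf_j}$, Theorem \ref{FF}(ii) gives $y\in\z_\lf$.

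We prove the opposite inclusion by induction on the degree $d$, the case $d=0$ being
clear. By Theorem \ref{FF}(i), $p$ maps $\z_\lf$ onto the invariant polynomials on
$\lf$. The kernel is the ideal $I$ generated by $T\z_\lf$. A homogeneous $y\in I$ of
degree at most $d$ has the form $\sum_k b_k\,Tc_k$, with $b_k,c_k\in\z_\lf$ homogeneous
of degree less than $d$. By induction it has the lift
$\tilde y=\sum_k\tilde b_k\,T\tilde c_k$. Since $pT=0$, we have $p(\tilde y)=0$. In
particular, $I_d\subset Z'$.

Now take $f\ne0$ of degree $d$ and $a$ as in Lemma \ref{slice}. Suppose that the lowest
component $y$ of $a$ has degree less than $d$. Then $y\in Z'\subset\z_\lf$ and $p(y)=0$,
so $y\in I$. Replacing $a$ by $a-\tilde y$ raises the lowest degree and does not change
$p(a)$. After finitely many steps we obtain an element of $Z'_d$ with image $f$. Thus
$Z'_d$ contains $I_d$ and surjects onto $(\z_\lf)_d/I_d$.
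\end{proof}

\begin{proof}[Proof of Lemma \ref{limit}]
For $a\in U_d$ we have $\Phi^0(a)=\sum_{n\ge0}a^{(n)}u^{-d-n}$, where
$a^{(n)}\in U(\g[t])$ has degree $n$. Let $a\in\z_\lf$ have degree $d$. By Lemma
\ref{low} it has a lift $\tilde a=a+a_{d+1}+a_{d+2}+\dots\in Z$, with $a_k\in U_k$. The
coefficient of $u^{-d-n}$ in $\Phi^0(\tilde a)$ lies in $\B^K$ and equals
\[
a^{(n)}+a_{d+1}^{(n-1)}+\dots+a_{d+n}^{(0)}.
\]
This proves the lemma for the generators $a^{(n)}$ of $\Bl$. The required property is
preserved by products, and by linear combinations of elements of equal degree.
\end{proof}

\begin{thebibliography}{KTWWY}

\bibitem[ACL]{ACL} T.~Arakawa, T.~Creutzig, A.~Linshaw, {\it $W$-algebras as coset
vertex algebras}, Invent. Math. {\bf 218} (2019)

\bibitem[BP]{BP} T.~Braden, N.~Proudfoot, {\it The hypertoric intersection cohomology
ring}, Invent. Math. {\bf 177} (2009), {\tt arXiv:0802.0641}

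\bibitem[CM]{CM} A.~Chervov, A.~Molev, {\it On higher order Sugawara operators}, Int.
Math. Res. Not. (2009)

\bibitem[D]{D} V.~Drinfeld, {\it Hopf algebras and the quantum Yang--Baxter equation},
Soviet Math. Dokl. {\bf 32} (1985)

\bibitem[EV]{EV} S.~Ekhammar, D.~Volin, {\it Bethe algebra using pure spinors},
{\tt arXiv:2104.04539}

\bibitem[FF]{FF} B.~Feigin, E.~Frenkel, {\it Affine Kac--Moody algebras at the critical
level and Gelfand--Dikii algebras}, Int. J. Mod. Phys. A {\bf 7}, Suppl. 1A (1992)

\bibitem[FFRe]{FFRe} B.~Feigin, E.~Frenkel, N.~Reshetikhin, {\it Gaudin model, Bethe
ansatz and critical level}, Comm. Math. Phys. {\bf 166} (1994)

\bibitem[FFRy]{FFRy} B.~Feigin, E.~Frenkel, L.~Rybnikov, {\it Opers with irregular
singularity and spectra of the shift of argument subalgebra}, Duke Math. J. {\bf 155}
(2010)

\bibitem[FFT]{FFT} B.~Feigin, E.~Frenkel, V.~Toledano Laredo, {\it Gaudin models with
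irregular singularities}, Adv. Math. {\bf 223} (2010)

\bibitem[FL]{FL} G.~Fourier, P.~Littelmann, {\it Weyl modules, Demazure modules,
KR-modules, crystals, fusion products and limit constructions}, Adv. Math. {\bf 211}
(2007)

\bibitem[F]{F} E.~Frenkel, {\it Langlands correspondence for loop groups}, Cambridge
Univ. Press, 2007

\bibitem[FG]{FG} E.~Frenkel, D.~Gaitsgory, {\it Weyl modules and opers without
monodromy}, Progr. Math. {\bf 279} (2010), {\tt arXiv:0706.3725}

\bibitem[FK]{FK} I.~Frenkel, V.~Kac, {\it Basic representations of affine Lie algebras
and dual resonance models}, Invent. Math. {\bf 62} (1980)

\bibitem[GTW]{GTW} S.~Gautam, V.~Toledano Laredo, C.~Wendlandt, {\it The meromorphic
$R$-matrix of the Yangian}, Progr. Math. {\bf 340} (2021)

\bibitem[GRTV]{GRTV} V.~Gorbounov, R.~Rim\'anyi, V.~Tarasov, A.~Varchenko, {\it Quantum
cohomology of the cotangent bundle of a flag variety as a Yangian Bethe algebra},
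J. Geom. Phys. {\bf 74} (2013)

\bibitem[H]{H} T.~Hausel, {\it Commutative avatars of representations of semisimple Lie
groups}, Proc. Natl. Acad. Sci. USA {\bf 121} (2024)

\bibitem[IKR]{IKR} A.~Ilin, J.~Kamnitzer, L.~Rybnikov, {\it Gaudin models and moduli
space of flower curves}, {\tt arXiv:2407.06424}

\bibitem[IMR]{IMR} A.~Ilin, I.~Mashanova-Golikova, L.~Rybnikov, {\it Spectra of Bethe
subalgebras of $Y(\mathfrak{gl}_n)$ in tame representations}, {\tt arXiv:2109.03170}

\bibitem[IR]{IR} A.~Ilin, L.~Rybnikov, {\it On classical limits of Bethe subalgebras in
Yangians}, Transform. Groups {\bf 26} (2021), {\tt arXiv:2009.06934}

\bibitem[KTWWY]{KTWWY} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes, O.~Yacobi,
{\it Highest weights for truncated shifted Yangians and product monomial crystals},
J. Comb. Algebra {\bf 3} (2019)

\bibitem[KN]{KN} R.~Kodera, K.~Naoi, {\it Loewy series of Weyl modules and the
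Poincar\'e polynomials of quiver varieties}, Publ. RIMS {\bf 48} (2012),
{\tt arXiv:1103.4207}

\bibitem[KMR]{KMR} V.~Krylov, I.~Mashanova-Golikova, L.~Rybnikov, {\it Bethe subalgebras
in Yangians and Kirillov--Reshetikhin crystals}, {\tt arXiv:2212.11995}

\bibitem[MP]{MP} M.~McBreen, N.~Proudfoot, {\it Intersection cohomology and quantum
cohomology of conical symplectic resolutions}, Algebr. Geom. {\bf 2} (2015),
{\tt arXiv:1410.6240}

\bibitem[MN]{MN} K.~McGerty, T.~Nevins, {\it Kirwan surjectivity for quiver varieties},
Invent. Math. {\bf 212} (2018)

\bibitem[MTV1]{MTV1} E.~Mukhin, V.~Tarasov, A.~Varchenko, {\it Schubert calculus and
representations of the general linear group}, J. Amer. Math. Soc. {\bf 22} (2009)

\bibitem[MTV2]{MTV2} E.~Mukhin, V.~Tarasov, A.~Varchenko, {\it Spaces of
quasi-exponentials and representations of $\mathfrak{gl}_N$}, J. Phys. A {\bf 41} (2008)

\bibitem[MTV3]{MTV3} E.~Mukhin, V.~Tarasov, A.~Varchenko, {\it Bethe algebra of
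homogeneous XXX Heisenberg model has simple spectrum}, Comm. Math. Phys. {\bf 288} (2009)

\bibitem[MTV4]{MTV4} E.~Mukhin, V.~Tarasov, A.~Varchenko, {\it Spaces of
quasi-exponentials and representations of the Yangian $Y(\mathfrak{gl}_N)$}, Transform.
Groups {\bf 19} (2014)

\bibitem[N1]{N1} H.~Nakajima, {\it Quiver varieties and Kac--Moody algebras}, Duke Math.
J. {\bf 91} (1998)

\bibitem[N2]{N2} H.~Nakajima, {\it Quiver varieties and finite dimensional
representations of quantum affine algebras}, J. Amer. Math. Soc. {\bf 14} (2001)

\bibitem[N3]{N3} H.~Nakajima, {\it Quiver varieties and branching}, SIGMA {\bf 5} (2009),
003

\bibitem[RSTV]{RSTV} R.~Rim\'anyi, V.~Schechtman, V.~Tarasov, A.~Varchenko,
{\it Cohomology of a flag variety as a Bethe algebra}, Funct. Anal. Appl. {\bf 45}
(2011), {\tt arXiv:1102.0816}

\bibitem[R1]{R1} L.~Rybnikov, {\it Uniqueness of higher Gaudin Hamiltonians}, Rep. Math.
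Phys. {\bf 61} (2008)

\bibitem[R2]{R2} L.~Rybnikov, {\it A proof of the Gaudin Bethe Ansatz conjecture}, Int.
Math. Res. Not. (2020), {\tt arXiv:1608.04625}

\bibitem[TG]{TG} Y.~Tan, N.~Guay, {\it Local Weyl modules and cyclicity of tensor
products for Yangians}, J. Algebra {\bf 432} (2015)

\bibitem[V]{V} M.~Varagnolo, {\it Quiver varieties and Yangians}, Lett. Math. Phys.
{\bf 53} (2000)

\bibitem[W]{W} B.~Webster, {\it Centers of KLR algebras and cohomology rings of quiver
varieties}, {\tt arXiv:1504.04401}

\end{thebibliography}
\end{document}
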